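\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\def\ee{{\rm e}}
\def\dd{{\rm d}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\Li{{\rm Li}}
\def\gap{{\rm gap}}
\def\cC{\mathcal{C}}
\def\cP{\mathcal{P}}
\def\cH{\mathcal{H}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}

\begin{document}

\title{The spectral gap of the totally asymmetric exclusion process on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Driven particle systems of size $L$ are expected to relax on the time scale $L^{3/2}$. For the totally asymmetric exclusion process on a ring, Gwa and Spohn turned this into a formula for the spectral gap, assuming that a particular Bethe state is the slowest one. We prove this assumption for large systems and establish the formula at every density: with $N=\rho L$ particles, the gap is $13.018\ldots\times\sqrt{\rho(1-\rho)}\,L^{-3/2}$, with relative error $O(1/\min\{N,L-N\})$. We also determine all eigenvalues whose real part is of this order. The proof treats the Bethe equation as the characteristic equation of a critically loaded discrete queue.
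\end{abstract}

\section{Introduction}

A reversible exclusion process on $L$ sites needs a time of order $L^2$ to forget its initial state. When the particles are driven in one direction, the Kardar--Parisi--Zhang theory predicts the shorter time $L^{3/2}$. The standard test case is the totally asymmetric simple exclusion process (TASEP) on a ring, which can also be viewed as a closed cycle of identical exponential queues. Its rate of convergence to equilibrium is the \emph{spectral gap} of a non-normal generator, and the variational principles for reversible chains do not determine it.

Following Dhar \cite{Dhar}, Gwa and Spohn \cite{GS} used the Bethe ansatz to predict that the gap at half filling behaves as $6.509\ldots L^{-3/2}$. Kim \cite{Kim} and Golinelli and Mallick \cite{GM1,GM2} extended and simplified the calculation, and Prolhac \cite{Pro} described the higher eigenvalues as particle--hole excitations. These derivations first select a solution of the Bethe equations and then expand it for large $L$. The selection is supported by numerical evidence. A proof has to show that none of the other solutions, of which there are exponentially many, decays more slowly.

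On the rigorous side, Baik and Liu \cite{BL} obtained limit laws for the current on the time scale $L^{3/2}$. Schmid and Sly \cite{SS} proved that the mixing time with $N$ particles is of order $L^2/\sqrt{\min\{N,L-N\}}$, which gives a lower bound of the predicted order for the gap. Completeness of the Bethe ansatz is studied in \cite{BDS,IM}. To our knowledge, neither the Gwa--Spohn asymptotics nor the identification of the slowest state has been proved. We prove both, uniformly in the density and with an error estimate.

Our approach comes from the work of Mathijsen, Janssen, van Leeuwaarden and Zwart \cite{MJLZ} on queues with overdispersed demand. They express the performance of a discrete queue through Pollaczek integrals associated with an equation $z^s=\tilde A(z)$. In heavy traffic the saddle point approaches a singularity of the integrand. They deal with this by a substitution, going back to \cite{dB}, that makes the exponent exactly quadratic and so compares the queue with a Gaussian random walk. The Bethe equation of the TASEP is of the same type, with binomial demand, load one and an additional complex parameter. We use Pollaczek integrals along the entire path on which the exponent is real, which gives bounds for all values of that parameter.

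The limiting functions that we obtain are those found in \cite{DL,GM1,Pro}, and related asymptotics of Bethe roots appear in \cite{BL}. The new steps are an a priori bound that confines every slow state to a neighbourhood of the saddle point (Proposition~\ref{loc}), and a comparison argument that identifies the slowest state without numerical computation (Lemma~\ref{minlem}).\\

\noindent\textbf{Structure of the paper}. Section~\ref{model} defines the process and expresses its eigenvalues through Pollaczek integrals. Section~\ref{limits} gives the scaling limit of the low-lying spectrum. Section~\ref{robust} contains the main result, on the gap, and Section~\ref{insights} discusses it. The remaining proofs are in two appendices.

\section{Model description and preliminaries}\label{model}

We place $N$ particles on $\mathbb{Z}/L\mathbb{Z}$, with $1\le N<L$ and at most one particle per site. Each particle moves one step to the right at rate one, provided that the target site is vacant. The generator is
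\[
(Mf)(c)=\sum_{c\to c'}\bigl(f(c')-f(c)\bigr),
\]
where the sum runs over the allowed moves. The chain is irreducible, so all nonzero eigenvalues have negative real part. Define
\[
\gap(L,N)=\min\{-\Re\lambda:\ \lambda\neq0\text{ is an eigenvalue of }M\}.
\]
This is the exponential decay rate of the worst-case total variation distance to equilibrium. We write
\[
\rho=\frac NL,\qquad \sigma^2=\rho(1-\rho),\qquad \nu=\sigma\sqrt L,\qquad
\eps=\sigma L^{-3/2}=\frac{\sigma^2}{L\nu}=\frac{\sigma^4}{\nu^3}.
\]

\begin{assumption}\label{as}
{\rm (Many particles and many vacancies)} The pair $(L,N)$ runs through a sequence along which $\nu\to\infty$.
\end{assumption}

Note that $\nu^2$ lies between $\frac12\min\{N,L-N\}$ and $\min\{N,L-N\}$. The density may thus tend to $0$ or $1$, or have no limit. Constants $c,C$ and constants implied by $O(\cdot)$ never depend on $L$ or $N$.

Call a multiset $\{w_1,\dots,w_N\}\subset\mathbb{C}$ a \emph{Bethe set} with parameter $B\in\mathbb{C}$ if
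\begin{equation}\label{bethe}
\prod_{j}(w-w_j)\ \text{ divides }\ w^N(1+w)^{L-N}-B,\qquad
B\prod_j(1+w_j)=(-1)^{N-1}\prod_j w_j .
\end{equation}

\begin{lemma}\label{bethelem}
Every eigenvalue of $M$ equals $\sum_jw_j$ for some Bethe set. Conversely, if a Bethe set has $B\ne0$ and distinct elements, then $\sum_j w_j$ is an eigenvalue.
\end{lemma}

The ansatz is classical, and we claim no novelty for this lemma. Appendix~\ref{appB} gives a proof in the form that we need. If $B=0$, then $\sum_jw_j\in\{0,-1,-2,\dots\}$. Since $\eps\to0$, this case is irrelevant for nonzero eigenvalues with real part $O(\eps)$.

For $B\neq0$, the equation $w^N(1+w)^{L-N}=B$ can be written as
\begin{equation}\label{roots}
g(w):=\Bigl(\frac{-w}{\rho}\Bigr)^{N}\Bigl(\frac{1+w}{1-\rho}\Bigr)^{L-N}=-\ee^{v},
\qquad v=x+i\theta,\quad|\theta|\le\pi .
\end{equation}
We refer to its $L$ solutions as the \emph{roots}. With $z=\ee^{-\eta}=-(1-\rho)w/(\rho(1+w))$, it becomes
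\[
z^N=-\ee^v(1-\rho+\rho z)^L .
\]
For $-\ee^v=1$ this is the characteristic equation of a queue with capacity $N$ and ${\rm Bin}(L,\rho)$ demand per period. In terms of $\eta$,
\begin{equation}\label{Lam}
g=\ee^{-L\Lambda(\eta)},\qquad w=\Lambda'(\eta)-\rho,\qquad
\Lambda(\eta)=\ln\bigl((1-\rho)\ee^{\rho\eta}+\rho\,\ee^{-(1-\rho)\eta}\bigr).
\end{equation}
We have $\Lambda(0)=\Lambda'(0)=0$ and
\begin{equation}\label{Lam2}
\Lambda''=\frac{\sigma^2\ee^{-\eta}}{(1-\rho+\rho\ee^{-\eta})^2}=\sigma^2-(1-2\rho)\Lambda'-(\Lambda')^2 .
\end{equation}
The saddle point is $\eta=0$, that is, $w=-\rho$. It is the only possible multiple root, and it is a root only when $v=\pm i\pi$.

\subsection{Expressions for the eigenvalues}

Let $\cC$ be the curve $w(\ph)$, $-\pi<\ph<\pi$, given by the equivalent formulas
\[
1+w=\ee^{i\rho\ph}\,\frac{\sin((1-\rho)\ph)}{\sin\ph},\qquad
-w=\ee^{-i(1-\rho)\ph}\,\frac{\sin(\rho\ph)}{\sin\ph}.
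\]
This parametrization is familiar from the Fuss--Catalan densities. The curve is simple, tends to infinity at both ends, and crosses the real axis only at $-\rho$. Along it, $\Im\eta=\ph$ and $g=\ee^{\tau}$ with $\tau$ real. Write $\ln(u/\sin u)=\sum_{j\ge1}d_ju^{2j}$, where $d_j>0$ and $d_1=1/6$. Then
\begin{equation}\label{tau}
\tau=L\sum_{j\ge1}d_j\bigl(1-\rho^{2j+1}-(1-\rho)^{2j+1}\bigr)\ph^{2j}.
\end{equation}
The factor in brackets is the probability that $2j+1$ coin tosses with bias $\rho$ are not all equal. It is at most $(2j+1)\sigma^2$, with equality for $j=1$.

So $\tau$ increases from $0$ to $\infty$ on $[0,\pi)$. Denote the inverse by $\ph(\tau)$, and put $Y(\tau)=\Im w(\ph(\tau))$. Then
\begin{equation}\label{glob}
\ph(\tau)\le\frac{\sqrt{2\tau}}{\nu},\qquad
0<\ph'(\tau)\le\frac{\ph(\tau)}{2\tau},\qquad
0\le Y(\tau)\le\sigma^2\ph(\tau)\,\ee^{\tau/L}.
\end{equation}
The first two bounds follow from the positivity of the coefficients in \eqref{tau}, and the second implies that $\ph(\tau)/\sqrt\tau$ is nonincreasing. For the third, use $Y=|w|\sin((1-\rho)\ph)=|1+w|\sin(\rho\ph)$. This bounds $Y/(\sigma^2\ph)$ by both $|w|/\rho$ and $|1+w|/(1-\rho)$, and hence by their weighted geometric mean $\ee^{\tau/L}$.

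For $|\theta|<\pi$ no root lies on $\cC$. Letting $x\to-\infty$, we see that $N$ roots lie on the side of $\cC$ that contains $0$. We call these \emph{inner} and the other roots \emph{outer}. On the lines $\theta=\pm\pi$, this classification and all functions of $v$ are defined by continuity from inside the strip. Using the principal logarithm, define
\begin{equation}\label{UV}
U(v)=\frac1\pi\int_0^\infty\ln(1+\ee^{v-\tau})\,\ph'(\tau)\,\dd\tau,\qquad
V(v)=\frac1{\pi L}\int_0^\infty\ln(1+\ee^{v-\tau})\,Y(\tau)\,\dd\tau .
\end{equation}
The singularities of the logarithm are integrable, and $U,V$ are continuous on the closed strip.

\begin{lemma}\label{poll}
Choose $N$ roots by deleting a collection $\cH$ of inner roots and adding a collection $\cP$ of equally many outer roots. Their sum is
\begin{equation}\label{E}
E=\sigma^2U+V+\sum_{\cP}w-\sum_{\cH}w ,
\end{equation}
and they form a Bethe set if and only if
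\begin{equation}\label{D}
D:=U+\sum_{\cP}\eta-\sum_{\cH}\eta\ \in\ 2\pi i\mathbb{Z}.
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may take $|\theta|<\pi$ in the identities below. Let $F$ be either $\ln(1+w)$ or $w-(1-\rho)\ln(1+w)$. Apply the argument principle to $1+\ee^v/g$ on the inner side of $\cC$, and integrate by parts. Large arcs do not contribute, because $1/g=O(|w|^{-2})$ and $F'$ is bounded. Combining the two conjugate halves of $\cC$ gives the Pollaczek-type formula
\[
\sum_{\rm inner}F(w)=\frac1\pi\int_0^\infty\ln(1+\ee^{v-\tau})\,\dd\,\Im F(w(\ph(\tau))).
\]
For the first choice, $\Im F=\rho\ph$. For the second, $\dd F=w\,\dd\tau/L$, since $g'/g=L(w+\rho)/(w(1+w))$. The two sums are therefore $\rho U$ and $V$, and \eqref{E} follows.

Next, let $\Pi=(-1)^{N-1}B^{-1}\prod_{\rm inner}w/(1+w)$. Multiplying the equations for the inner roots gives $\Pi^N=\prod_{\rm inner}(1+w)^{-L}=\ee^{-NU}$. As $x\to-\infty$, we have $\Pi\to1$ and $U\to0$. Hence $\Pi=\ee^{-U}$. Since $w/(1+w)$ is a constant multiple of $\ee^{-\eta}$, the corresponding product over the chosen roots is $\ee^{-D}$. The second condition in \eqref{bethe} says that this product equals one.
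\end{proof}

\section{Scaling limits}\label{limits}

The Gaussian counterparts of \eqref{UV} are
\begin{align*}
U_\infty(v)&=\frac1\pi\int_0^\infty\frac{\ln(1+\ee^{v-\tau})}{\sqrt{2\tau}}\,\dd\tau=-\frac{\Li_{3/2}(-\ee^v)}{\sqrt{2\pi}},\\
V_\infty(v)&=\frac1\pi\int_0^\infty\ln(1+\ee^{v-\tau})\sqrt{2\tau}\,\dd\tau=-\frac{\Li_{5/2}(-\ee^v)}{\sqrt{2\pi}} .
\end{align*}
For $a\in\mathbb{Z}+\frac12$, let $\kappa_a(v)=(4\pi ia-2v)^{1/2}$, with the principal square root. An \emph{excitation} is a pair $(P,H)$ of finite nonempty subsets of $\mathbb{Z}+\frac12$ with $|P|=|H|$. Let $R$ be the union of $P$ and $H$ counted with multiplicity, and put
\[
k=\sum_{a\in P}a-\sum_{a\in H}a,\qquad
\Phi_R=U_\infty-\sum_{a\in R}\kappa_a,\qquad
\Psi_R=-V_\infty-\frac13\sum_{a\in R}\kappa_a^3 .
\]
Observe that $\Psi_R'=-\Phi_R$. The next result confirms the description of the low-lying eigenvalues in \cite{Pro}.

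\begin{theorem}\label{spec}
Under Assumption~\ref{as} the following hold.
\begin{enumerate}
\item[{\rm (i)}] For every excitation $(P,H)$ and every zero $v$ of $\Phi_R$ with $|\Im v|\le\pi$, there are eigenvalues of $M$ satisfying
\begin{equation}\label{lamexp}
\lambda=-\frac{2\pi i(1-2\rho)k}{L}-\eps\bigl(\Psi_R(v)+o(1)\bigr).
\end{equation}
\item[{\rm (ii)}] Every sequence of nonzero eigenvalues with $\Re\lambda=O(\eps)$ has a subsequence that satisfies \eqref{lamexp} for some excitation and some such zero.
\end{enumerate}
\end{theorem}

The proof is completed in Appendix~\ref{appA}. It has a local and a global part, and both are used again in Section~\ref{robust}.

For the local part we make the exponent quadratic, as in \cite{MJLZ}. By \eqref{Lam2}, $\Lambda''/\sigma^2$ is analytic and bounded on $|\eta|\le\frac12$, uniformly in $\rho$. So the equation $\Lambda(G(t))=\frac12\sigma^2t^2$ has a solution $G(t)=t+O(t^2)$ with real coefficients, analytic and uniformly bounded on a disc that does not depend on $\rho$. The substitution
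\[
\eta=G(\xi/\nu)\qquad\text{gives}\qquad g=\ee^{-\xi^2/2}.
\]
On $\cC$ we have $\Im\eta=\ph$ and $\Re\eta=O(\ph^2)$ for small $\ph$, and there $\xi^2=-2\tau$. Hence, in any bounded region of the $\xi$-plane and for large $\nu$, the curve $\cC$ is the imaginary axis. In that region the inner roots are exactly the points $\xi=\kappa_a(v)$ and the outer roots are the points $\xi=-\kappa_a(v)$.

An excitation thus defines $\cH=\{\xi=\kappa_a:a\in H\}$ and $\cP=\{\xi=-\kappa_a:a\in P\}$. It also defines functions $D(v)$ and $E(v)$ through Lemma~\ref{poll}, where we take $\eta=G(\xi/\nu)$ in \eqref{D}.

\begin{lemma}\label{saddle}
Fix an excitation. Uniformly on compact subsets of $|\Im v|\le\pi$,
\begin{align}
\nu D&=\Phi_R+O(\nu^{-1}),\label{Dexp}\\
E&=\sigma^2D-\frac{2\pi i(1-2\rho)k}{L}
-\eps\Bigl[\Psi_R-\frac{b_\rho}{\nu}\Bigl(\sum_{a\in P}\kappa_a^4-\sum_{a\in H}\kappa_a^4\Bigr)+O(\nu^{-2})\Bigr],\label{Eexp}
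\end{align}
where $b_\rho$ is real and bounded uniformly in $\rho$.
\end{lemma}

\begin{proof}
For $\tau\le\nu^2/2$ we have $\ph\le1$. There \eqref{tau} and $Y=\sin(\rho\ph)\sin((1-\rho)\ph)/\sin\ph$ give
\[
\nu\ph'(\tau)=\frac{1+O(\tau/\nu^2)}{\sqrt{2\tau}},\qquad
\frac{\nu Y(\tau)}{\sigma^2}=\sqrt{2\tau}\,\bigl(1+O(\tau/\nu^2)\bigr).
\]
By \eqref{glob} and $L\ge2$, larger values of $\tau$ contribute $O(\ee^{-c\nu^2})$ to $\nu U$ and $V/\eps$. Therefore
\begin{equation}\label{UVexp}
\nu U=U_\infty+O(\nu^{-2}),\qquad V/\eps=V_\infty+O(\nu^{-2}).
\end{equation}
Together with $G(t)=t+O(t^2)$, this proves \eqref{Dexp}.

Put $h(\eta)=\Lambda'(\eta)-\sigma^2\eta+(1-2\rho)\Lambda(\eta)$. By \eqref{Lam2}, $h'=-(\Lambda')^2$. So $h/\sigma^4$ is uniformly bounded near the origin, and for bounded $\xi$,
\[
h(G(\xi/\nu))=\eps\bigl(-\tfrac13\xi^3+b_\rho\xi^4/\nu+O(\nu^{-2})\bigr)
\]
with $b_\rho$ real and bounded. At a root with label $a$ we have $L\Lambda=2\pi ia-v$. Insert $w=-\rho+\sigma^2\eta-(1-2\rho)\Lambda+h$ in \eqref{E} and use $|P|=|H|$ to obtain
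\[
E=\sigma^2D-\frac{2\pi i(1-2\rho)k}{L}+V+\sum_{\cP}h-\sum_{\cH}h .
\]
This gives \eqref{Eexp}.
\end{proof}

The global part states that Lemma~\ref{saddle} covers every slow state. It is proved in Appendix~\ref{appA}.

\begin{proposition}\label{loc}
For each $K>0$ there is a constant $C_K$ such that the following holds for large $\nu$. Every Bethe set with $B\ne0$ and $-\Re\sum_jw_j\le K\eps$ has $|x|\le C_K$, arises from an excitation whose labels satisfy $|a|\le C_K$, and has $D(v)=0$.
\end{proposition}

\section{Robust approximation of the gap}\label{robust}

Write $\Phi_*$ and $\Psi_*$ for the functions with $R=\{-\frac12,\frac12\}$. On the real axis,
\[
\Phi_*(x)=U_\infty(x)-2\,\Re(2\pi i-2x)^{1/2}.
\]
This function has a positive derivative and tends to $+\infty$. Since $U_\infty(0)\le(2\pi)^{-1/2}$, it is negative at $0$. It therefore has a unique real zero $x_*$, which is simple and positive. Define
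\begin{equation}\label{gamma}
\gamma=\Psi_*(x_*)=\frac{\Li_{5/2}(-\ee^{x_*})}{\sqrt{2\pi}}-\frac23\,\Re(2\pi i-2x_*)^{3/2}.
\end{equation}
As $\Psi_*'=-\Phi_*$ and $V_\infty(0)\le(2\pi)^{-1/2}$, we have $\gamma\ge\Psi_*(0)>0$.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ such that, whenever $\min\{N,L-N\}\ge n_0$,
\begin{equation}\label{maineq}
\gap(L,N)=\gamma\,\frac{\sqrt{\rho(1-\rho)}}{L^{3/2}}\Bigl(1+O\Bigl(\frac1{\min\{N,L-N\}}\Bigr)\Bigr).
\end{equation}
The gap is attained only by one eigenvalue $\lambda_1$ and its conjugate. This eigenvalue comes from the excitation $P=\{\frac12\}$, $H=\{-\frac12\}$, and
\[
\Im\lambda_1=-2\pi(1-2\rho)/L+O(\eps/\nu).
\]
If $L=2N$, then $\lambda_1$ is real.
\end{theorem}

The difficulty is that the zeros of the functions $\Phi_R$ are not explicit. We show that each zero maximizes $\Re\Psi_R$ along its horizontal line. All excitations can then be compared at the common abscissa $x_*$, where the comparison reduces to convexity.

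\begin{lemma}\label{minlem}
If $(P,H)$ is an excitation, $|\Im v|\le\pi$ and $\Phi_R(v)=0$, then $\Re\Psi_R(v)\ge\gamma$. Equality holds only for $R=\{-\frac12,\frac12\}$ and $v=x_*$.
\end{lemma}

\begin{proof}
Conjugation replaces $R$ by $-R$, so we may take $v=x_0+i\theta$ with $0\le\theta\le\pi$.

\emph{Step 1: the zero is a horizontal maximum.} Put $\ell(s)=\ln|1+\ee^{s+i\theta}|$ and $A(x)=\Re U_\infty(x+i\theta)$. We claim that
\begin{equation}\label{mono}
x<x'\ \text{ and }\ A(x)\ge0\quad\Longrightarrow\quad A(x)<A(x').
\end{equation}
For $\theta\le\pi/2$ this holds because $\ell$ is strictly increasing. For $\theta>\pi/2$, let $s_0=\ln(-\cos\theta)$. Then $\ell$ is negative and decreasing to the left of $s_0$, and increasing to its right. Thus $A(x)<0$ for $x\le s_0$. For $x>s_0$, the substitution $\tau=(x-s_0)(1-u)$ gives
\[
\frac{A(x)}{\sqrt{x-s_0}}=\frac1{\pi\sqrt2}\int_{-\infty}^1\frac{\ell(s_0+(x-s_0)u)}{\sqrt{1-u}}\,\dd u .
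\]
The integrand increases strictly with $x$, both for $u>0$ and for $u<0$. This proves \eqref{mono}.

Each $\Re\kappa_a(x+i\theta)$ is nonnegative and nonincreasing in $x$. In particular $A(x_0)\ge0$. By \eqref{mono}, $\Re\Phi_R(x+i\theta)$ is negative for $x<x_0$ and positive for $x>x_0$. Now integrate $\Psi_R'=-\Phi_R$; for $\theta=\pi$ the integrated identity holds by continuity. We get
\begin{equation}\label{hmax}
\Re\Psi_R(v)\ge\Re\Psi_R(x_*+i\theta),\qquad\text{strictly unless }x_0=x_* .
\end{equation}

\emph{Step 2: two multisets have no zeros.} We have $\Im U_\infty\ge0$ and $\Im\kappa_{-1/2}<0$. So $\Im\Phi_R>0$ when $R=\{-\frac12,-\frac12\}$.

For $R=\{\frac12,\frac12\}$, consider the function $\Im\kappa_{1/2}-\Im U_\infty$ on $0\le\Im v\le\pi$. It is continuous, harmonic in the interior, and $O(1+|x|^{1/2})$. It is positive on the lower boundary. It vanishes on the upper boundary, where both terms equal $\sqrt{2\max\{x,0\}}$. By the Phragm\'en--Lindel\"of principle it is nonnegative, so
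\[
\Im\Phi_R\le-\Im\kappa_{1/2}\le0 .
\]
A zero would need $\Im\kappa_{1/2}=0$, which means $\theta=\pi$ and $x\le0$. But there $\Re U_\infty<0$, and so $\Re\Phi_R<0$.

\emph{Step 3: comparison at $x_*$.} Let $J(s)=-\frac13\Re(is-2x_*)^{3/2}$. This function is even, and $J(0)=0$ because $x_*>0$. For $s>0$, the derivative $J'(s)=\frac12\Im(is-2x_*)^{1/2}$ is positive and strictly increasing. In particular $J\ge0$ and $J(4\pi)>2J(2\pi)$. We have
\[
\Re\Psi_R(x_*+i\theta)=-\Re V_\infty(x_*+i\theta)+\sum_{a\in R}J(4\pi a-2\theta),\qquad
\gamma=-V_\infty(x_*)+2J(2\pi).
\]
From the integral defining $V_\infty$ we see that $\Re V_\infty(x_*+i\theta)\le V_\infty(x_*)$, strictly unless $\theta=0$.

If $R$ contains a label with $|a|\ge\frac32$, then $|4\pi a-2\theta|\ge4\pi$, and the sum over $R$ exceeds $2J(2\pi)$. Otherwise $R$ contains both $\frac12$ and $-\frac12$, by Step 2. The sum is then at least
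\[
J(2\pi-2\theta)+J(2\pi+2\theta)\ge2J(2\pi).
\]
Together with \eqref{hmax}, this proves $\Re\Psi_R(v)\ge\gamma$. Equality forces $x_0=x_*$ and $\theta=0$, and it leaves no room for further labels in $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $P=\{\frac12\}$ and $H=\{-\frac12\}$. Fix a small disc centred at $x_*$ whose closure contains no other zero of $\Phi_*$. By \eqref{Dexp} and Rouch\'e's theorem, for large $\nu$ the function $D$ has exactly one zero $v_1$ in this disc, and $v_1=x_*+O(\nu^{-1})$. The roots at $v_1$ are distinct. Lemmas~\ref{bethelem} and~\ref{poll} therefore show that $\lambda_1=E(v_1)$ is an eigenvalue.

Since $\Psi_*'(x_*)=0$, we have $\Psi_*(v_1)=\gamma+O(\nu^{-2})$. Also, $\kappa_{1/2}^4-\kappa_{-1/2}^4=-16\pi iv_1$ is bounded and has real part $O(\nu^{-1})$. Hence \eqref{Eexp} gives
\[
-\Re\lambda_1=\eps\bigl(\gamma+O(\nu^{-2})\bigr),\qquad
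\Im\lambda_1=-2\pi(1-2\rho)/L+O(\eps/\nu).
\]
Interchanging $P$ and $H$ gives $\bar v_1$ and $\bar\lambda_1$. For $\rho=\frac12$, the function $\Lambda$ is even and $G$ is odd. Then $D$ and $E$ are real on the real axis. By uniqueness $v_1$ is real, and so is $\lambda_1$.

Suppose now that, along some sequence with $\nu\to\infty$, the gap is attained by an eigenvalue $\lambda\notin\{\lambda_1,\bar\lambda_1\}$. Then $-\Re\lambda\le\eps(\gamma+o(1))$. By Lemma~\ref{bethelem} and Proposition~\ref{loc}, we can pass to a subsequence on which $\lambda=E(v)$ and $D(v)=0$ for a fixed excitation, with $v\to v_\infty$. Lemma~\ref{saddle} gives $\Phi_R(v_\infty)=0$ and $\Re\Psi_R(v_\infty)\le\gamma$.

By Lemma~\ref{minlem}, $R=\{-\frac12,\frac12\}$ and $v_\infty=x_*$. So $v$ eventually lies in the disc, where the zero of $D$ is unique. This forces $\lambda\in\{\lambda_1,\bar\lambda_1\}$, a contradiction. The sequence was arbitrary, so the threshold $n_0$ is absolute.
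\end{proof}

\section{Main insights \& numerics}\label{insights}

The constant in \eqref{gamma} is the one evaluated numerically in \cite{GS,GM1}. In our normalization,
\[
x_*=3.5156\ldots,\qquad \gamma=13.018\ldots,\qquad \gamma/2=6.509\ldots.
\]
These decimals are not used in the proofs. We draw two conclusions from Theorem~\ref{main}.

\begin{itemize}
\item[(i)] The effective system size is $\nu^2=N(L-N)/L$, the variance of the demand per period in the associated queue. The same constant therefore applies to dilute systems. If $N\to\infty$ and $N/L\to0$, however slowly $N$ grows, then $\gap(L,N)\sim\gamma\sqrt N/L^2$.
\item[(ii)] The symmetrized process, with rate $\frac12$ in each direction, has the same stationary law. Its gap is $1-\cos(2\pi/L)$, as for a single particle \cite{CLR}. Driving the particles thus multiplies the gap by a factor asymptotic to $\gamma\nu/(2\pi^2)$.
\end{itemize}

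As a small example, take $L=4$ and $N=2$. Direct diagonalization gives the eigenvalues $0,-1,-1,(-3\pm i\sqrt7)/2,-3$. The gap $1$ comes from the Bethe set formed by the two solutions of $w(1+w)=i$, with $B=-1$. The leading term of \eqref{maineq} gives $0.81$.

Our argument does not give an explicit $n_0$, and we make no claim about multiplicities. It also does not cover the partially asymmetric process, whose Bethe equations do not reduce to one polynomial equation.

\appendix

\section{Proofs of convergence results}\label{appA}

For a root $w$, write $r=\Re\eta$. From $|g|=\ee^x$ we get
\begin{equation}\label{mod}
|1+w|=(1-\rho)\ee^{x/L+\rho r},\qquad |w|=\rho\,\ee^{x/L-(1-\rho)r},\qquad
|w|+|1+w|=\ee^{x/L+\Lambda(r)} .
\end{equation}
Let $r_0$ be the value of $r$ at the point $w(\ph(x))$ of $\cC$ if $x>0$, and let $r_0=0$ if $x\le0$. Define
\[
\chi(r)=\int_0^r\bigl(\ee^{\Lambda(2s)}-1\bigr)\,\dd s .
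\]
For real $s$, \eqref{Lam2} gives $\sigma^2\ee^{-|s|}\le\Lambda''(s)\le\sigma^2\ee^{|s|}$. So $\Lambda\ge0$ on the real line, $\chi$ is increasing, and
\begin{equation}\label{chi}
\Lambda(r)\le C\sigma^2r^2,\qquad c\,\sigma^2|r|^3\le|\chi(r)|\le C\sigma^2|r|^3\qquad(|r|\le1).
\end{equation}

The following identity splits the decay rate into a term that depends only on $v$ and a nonnegative cost for each exchanged root.

\begin{lemma}\label{energy}
Inner roots have $r\ge r_0$ and outer roots have $r\le r_0$. For a Bethe set with $B\ne0$,
\begin{equation}\label{ident}
-\Re E=\sigma^2(\ee^{2x/L}-1)\,\Re U-\Re V+\sigma^2\ee^{2x/L}\sum_{\cP\cup\cH}|\chi(r)-\chi(r_0)| .
\end{equation}
\end{lemma}

\begin{proof}
If $x<0$, no root lies on $|z|=1$, because $|g|\ge1$ there. Letting $x\to-\infty$ shows that the inner roots are those with $|z|<1$. The case $x=0$ follows by continuity.

Let $x>0$. A point of the closed upper half-plane is determined by $|w|$ and $|1+w|$. In \eqref{mod}, the sum of these two lengths exceeds one, and the difference $|1+w|-|w|$ increases strictly with $r$. The upper half of the level set $|g|=\ee^x$ is therefore a single arc, parametrized by the interval of $r$ on which the difference lies in $[-1,1]$. The arc runs from $(-\infty,-1)$ to $(0,\infty)$ and meets $\cC$ only at $r=r_0$. This proves the first assertion, using conjugation for the lower half-plane.

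By \eqref{mod}, $\Re w=\frac12(|1+w|^2-|w|^2-1)$ is an explicit function of $r$ for fixed $x$. Its derivative is $\sigma^2\ee^{2x/L}\ee^{\Lambda(2r)}$. Hence
\[
\Re w=\text{constant}+\sigma^2\ee^{2x/L}\bigl(r+\chi(r)\bigr).
\]
The real part of \eqref{D} reads
\begin{equation}\label{ReD}
\Re U=\sum_{\cH}r-\sum_{\cP}r .
\end{equation}
Substitute these two relations in \eqref{E}. Since $|\cP|=|\cH|$, the constants cancel and we may subtract $\chi(r_0)$ from every $\chi(r)$. The first assertion then fixes the signs and gives \eqref{ident}.
\end{proof}

\subsection{Proof of Proposition~\ref{loc}}

We may take $0\le\theta\le\pi$, by conjugation. Constants may depend on $K$.

\emph{Step 1: at least one root is exchanged.} Otherwise \eqref{D} gives $U\in2\pi i\mathbb{Z}$. By \eqref{UV}, $0\le\Im U\le\pi$, so $U=0$. But $\Im U$ vanishes only if $\theta=0$, where $U>0$, or if $\theta=\pi$ and $x\le0$, where $U<0$.

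\emph{Step 2: $x$ is bounded above.} Let $x\ge2$ and $I=\int_0^x\ph(\tau)\,\dd\tau$. As $\ph(\tau)/\sqrt\tau$ is nonincreasing, $I\ge\frac12x\ph(x)$. With $s^+=\max\{s,0\}$ and $\omega(s)=-\ln(1-\ee^{-|s|})$, we have
\[
s^+-\omega(s)\le\ln|1+\ee^{s+i\theta}|\le s^++\ee^{-|s|}.
\]
The function $\omega$ is integrable. By \eqref{glob}, $\ph'(\tau)\le\ph(x)/x$ for $\tau\ge x/2$. For $\tau\le x/2$ we have $\omega(x-\tau)\le\omega(1)$. It follows that
\[
\pi\,\Re U\ge\int_0^x(x-\tau)\ph'(\tau)\,\dd\tau-C\ph(x)=I-C\ph(x)\ge I(1-C/x).
\]
For $V$, use the last bound in \eqref{glob}, the inequality $\ph(\tau)\le\ph(x)\sqrt{\tau/x}$ for $\tau\ge x$, and $L\ge2$. This gives
\[
\pi L\,\Re V\le\sigma^2\ee^{x/L}\bigl(xI+C\ph(x)\bigr)\le\sigma^2\ee^{x/L}I\,(x+C).
\]
Now $\ee^{2x/L}-1\ge2(x/L)\ee^{x/L}$. Drop the last term of \eqref{ident}. For $x$ above an absolute constant we obtain
\[
-\Re E\ge\frac{\sigma^2\ee^{x/L}I}{\pi L}\,(x-C)\ge\frac{\sigma^2xI}{2\pi L}\ge\frac{x(x-1)}{2\pi}\,\eps .
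\]
The last step uses $I\ge(x-1)\ph(1)$ and $\ph(1)\ge1/\nu$, which holds for large $\nu$. Since $-\Re E\le K\eps$, we conclude that $x\le C$.

\emph{Step 3: $x$ is bounded below.} Let $x\le-1$, so that $r_0=0$. Since $|w|+|1+w|\ge1$, \eqref{mod} gives $\Lambda(r)\ge1/L$ for every root. By \eqref{chi}, $|r|\ge c/\nu$. Step 1, Lemma~\ref{energy} and \eqref{ReD} then give $\Re U\ge c/\nu$. On the other hand, \eqref{glob} gives
\[
\Re U\le\frac1\pi\int_0^\infty\frac{\ee^{x-\tau}}{\nu\sqrt{2\tau}}\,\dd\tau=\frac{\ee^x}{\nu\sqrt{2\pi}} .
\]
Hence $x\ge-C$.

\emph{Step 4: the exchanged roots are near the saddle point.} We now have $|x|\le C$. So $U=O(1/\nu)$ and $V=O(\eps)$ by \eqref{UVexp}, and $r_0=O(1/\nu)$ by the substitution of Section~\ref{limits}. By \eqref{ident}, each exchanged root satisfies
\[
|\chi(r)-\chi(r_0)|\le C\eps/\sigma^2=C\sigma^2/\nu^3 .
\]
The monotonicity of $\chi$ and \eqref{chi} imply $r=O(1/\nu)$.

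Write $\eta=r+i\psi$ with $|\psi|\le\pi$. Taking moduli in \eqref{Lam} gives
\[
2\sigma^2\ee^{(2\rho-1)r}(1-\cos\psi)=\ee^{2\Lambda(r)}-\ee^{-2x/L}=O(1/L),
\]
so $\psi=O(1/\nu)$. All exchanged roots therefore have bounded $\xi$. They come from an excitation with bounded labels, and in particular their number is bounded. Finally, $D=O(1/\nu)$ and $D\in2\pi i\mathbb{Z}$, so $D=0$ for large $\nu$. \qed

\subsection{Proof of Theorem~\ref{spec}}

For (ii), apply Lemma~\ref{bethelem} and Proposition~\ref{loc}. Pass to a subsequence on which the excitation is fixed and $v$ converges. Lemma~\ref{saddle} gives the result.

For (i), first let $|\Im v|<\pi$. The function $\Phi_R$ is analytic and not identically zero. By \eqref{Dexp} and Hurwitz's theorem, $D$ has zeros that converge to $v$. The roots at these zeros are distinct. Lemmas~\ref{bethelem} and~\ref{poll} provide eigenvalues, and \eqref{Eexp} gives \eqref{lamexp}.

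Next let $v=x+i\pi$; the lower boundary is symmetric. Since $\Re\Phi_R(i\pi)<0$, we have $x\ne0$. On a small disc around $v$ all roots are simple. The $N$ chosen roots thus continue analytically from the lower half of the disc to the upper half.

After the parameter is shifted by $-2\pi i$, the continued roots are described by another fixed pair $(P',H')$, possibly empty. All labels decrease by one. If $x>0$, the two roots $\pm\kappa_{1/2}$ also change sides, and they are the only ones that do. This adds the same label to both sets, removes it from both, or changes nothing. In each case $k$ is preserved.

The estimates of Lemma~\ref{saddle} hold on both half-discs. The functions $E$ and $\ee^{-D}$ are analytic on the whole disc, being a sum and a normalized product over the chosen roots. Since $D=O(1/\nu)$, the function $D$ is analytic there too. So $\nu D$ converges uniformly to an analytic continuation of $\Phi_R$, and Hurwitz's theorem applies as before. \qed

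\section{The Bethe ansatz}\label{appB}

We prove Lemma~\ref{bethelem}. For $y\in\mathbb{C}$, put $(M_yf)(c)=\sum_{c\to c'}(yf(c')-f(c))$. Consider \eqref{bethe} with its second condition replaced by
\begin{equation}\label{twist}
B\prod_j(1+w_j)=(-1)^{N-1}y^L\prod_jw_j .
\end{equation}

\emph{Eigenfunctions.} Take a solution with $y\ne0$, $B\ne0$ and distinct $w_i$, and set $u_i=(1+w_i)/y$. For $m\in\mathbb{Z}^N$ define
\[
f(m)=\det\bigl[u_i^{m_j-j}w_i^{\,j}\bigr]_{i,j=1}^N .
\]
A cyclic permutation of the columns gives
\[
f(m_2,\dots,m_N,m_1+L)=(-1)^{N-1}By^{N-L}\prod_i\frac{u_i}{w_i}\,f(m)=f(m),
\]
by \eqref{twist}. So $f$, restricted to $m_1<\dots<m_N<m_1+L$, is a function of the configuration on the ring.

Let $e_j$ be the $j$th unit vector. The difference $yf(m+e_j)-f(m)$ is the same determinant with the $(i,j)$ entry multiplied by $w_i$ for every $i$. Summing over $j$ gives $(\sum_iw_i)f(m)$. If $m_{j+1}=m_j+1$, the $j$th difference vanishes, because two columns coincide. By periodicity, the same holds for $j=N$ when $m_1+L=m_N+1$. Blocked moves therefore contribute nothing, and $M_yf=(\sum_iw_i)f$.

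Moreover, $f(1,\dots,N)=\det[w_i^j]\ne0$. With $y=1$ this proves the second assertion of the lemma.

\emph{Completeness for large $|y|$.} With $t=1/y$, the equations become
\[
u_j^{L-N}(u_j-t)^N=(-1)^{N-1}\prod_i(1-t/u_i),\qquad j=1,\dots,N.
\]
At $t=0$, every set of $N$ distinct solutions of $u^L=(-1)^{N-1}$ solves this system, with an invertible diagonal Jacobian. Each of these $\binom LN$ solutions extends to small $t$.

The rescaled eigenfunctions $\det[u_i^{m_j-j}(u_i-t)^j]$ tend to $\det[u_i^{m_j}]$ as $t\to0$. For $1\le m_1<\dots<m_N\le L$, these limits are the $N\times N$ minors of an invertible Vandermonde matrix, so they form a basis. For large $|y|$, every eigenvalue of $M_y$ is therefore of the form $\sum_jw_j$.

\emph{Passage to $y=1$.} The divisibility condition and \eqref{twist} define an algebraic set of points $(w_1,\dots,w_N,B,y)$. Its image under the map to $(\sum_jw_j,y)$ is constructible, by Chevalley's theorem.

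The polynomial $\det(\lambda-M_y)$ is monic in $\lambda$, so each irreducible component of its zero set has a point above every $y$. The image contains infinitely many points of each component, and hence all but finitely many. If $\lambda$ is an eigenvalue of $M_1$, there is therefore a sequence of solutions with $y\to1$ and $\sum_jw_j\to\lambda$.

Along this sequence $B$ is bounded. Indeed, $|B|\to\infty$ would force all $|w_j|\to\infty$, and then \eqref{twist} would give $|B|\to1$. The $w_j$ are thus bounded as well. A subsequential limit is a Bethe set with sum $\lambda$. \qed

\end{document}
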